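\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Poisson and GOE statistics on arbitrary graphs]{Eigenvector criteria for Poisson and GOE statistics of random Schr\"odinger operators on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local eigenvalue statistics of a random Schr\"odinger operator are expected to be Poisson where its eigenvectors are localized, and to be those of the Gaussian orthogonal ensemble (GOE) where they are extended. We prove criteria for both alternatives that hold on every sequence of finite graphs, at every energy and at every strength of the disorder.

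For smooth positive single-site densities we show that the rescaled eigenvalues are asymptotically Poisson, with a possibly random density, if and only if eigenvectors of nearby eigenvalues have vanishing overlap. For absolutely continuous densities with integrable derivative we show that delocalized eigenvectors are asymptotically Gaussian if and only if they are ergodic before the Heisenberg time, and that the eigenvalues then have GOE statistics.

No rates of decay or convergence are assumed. The proofs use neither a decomposition of the graph nor Dyson Brownian motion.
\end{abstract}

\maketitle

\section{Introduction}

The two phases of the Anderson model are expected to be visible in the eigenvalues of a large finite system. On the scale of their mean spacing the eigenvalues should form a Poisson process in the localized phase. In the extended phase they should follow the bulk statistics of the GOE \cite{AS}, and the eigenvectors should look like Gaussian random waves \cite{Ber}.

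The usual explanation is Dyson's \cite{Dys}. Under a small change of the potential two eigenvalues push each other apart with a force given by the overlap of their eigenvectors. Eigenvectors that live in different places produce no force. If a particle explores the whole system before the Heisenberg time, which is Thouless' criterion for a metal \cite{Tho}, the force should be that of the GOE. This explanation does not refer to the geometry of the graph.

The rigorous results do. Poisson statistics were derived from localization in one dimension by Molchanov \cite{Mol} and on $\Z^d$ by Minami \cite{Min}; see also \cite{GK}. Aizenman and Warzel treated finite trees \cite{AW06}. Geisinger \cite{Gei} treated graphs of degree at most $K+1$ on which fractional moments of the Green function decay at a rate of at least $43\ln K$. All these results give sufficient conditions. They do not say what Poisson statistics imply about the eigenvectors.

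On the extended side much is known about regular trees \cite{AW13,AL} and about the eigenvectors of graphs that approximate them \cite{AnSa,LL}. GOE statistics for weak disorder on random regular graphs were obtained in a recent preprint \cite{OAI}; for the adjacency matrix alone see also \cite{HHW,BH}. The proof in \cite{OAI} shows that eigenvectors are Gaussian by the entropy method of Backhausz and Szegedy \cite{BS}, which relies on the randomness and the tree structure of the graph. That ergodicity of eigenvectors can drive universality was shown for band matrices in \cite{BEYY}, where the off-diagonal entries are random and the ergodicity is quantitative.

Here we prove both parts of Dyson's picture for an arbitrary graph, using only the randomness of the potential. Vanishing overlap of eigenvectors is necessary and sufficient for Poisson statistics. Delocalization together with a rate-free form of Thouless' criterion implies Gaussian eigenvectors and GOE statistics.

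On an arbitrary graph there are no small boundaries along which to decouple and no recursion for the Green function. There is also no mean-field noise, since only $n$ entries of an $n\times n$ matrix are random. We use instead that the local statistics do not notice a change of the potential at a few randomly chosen vertices. A heuristic argument of this type was given by Chalker, Lerner and Smith \cite{CLS}. For the Poisson criterion we change the potential by Cauchy jumps, whose mean effect is explicit, as in Lloyd's model \cite{Llo}. For the GOE criterion we sample the eigenvectors at random vertices and deduce the statistics from their Gaussianity, a plan we take from \cite{OAI}. We carry out both steps differently. Gaussianity comes from one integration by parts, averaged over many energy scales, and the limit process is identified through the circular orthogonal ensemble.

Section~\ref{sec:main} states the results. Section~\ref{sec:strategy} reduces them to five propositions, which are proved in the rest of the paper.

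\section{Main results}\label{sec:main}

Let $\G_n$ be a graph with $n$ vertices. On $\ell^2(\G_n)$ we consider
\[
H_n=A_n+V ,
\]
where $A_n$ is the adjacency matrix or any other real symmetric matrix. It may be random if it is independent of $V$. The values $V_x$ of the potential are independent with a common density $\rho$, which includes the coupling constant and does not depend on $n$. Throughout we assume that $\rho$ is absolutely continuous with $\rho'\in L^1(\R)$. In particular $\rho$ is bounded and continuous.

Fix $E\in\R$. Let $E_j$ be the eigenvalues of $H_n$ and $\psi_j$ real orthonormal eigenvectors, and put
\[
u_j=n(E_j-E),\qquad \nu_n=\sum_j\delta_{u_j}.
\]
We label the eigenvalues increasingly by $j\in\Z$ so that $u_{-1}<0\le u_0$. For unused labels we set $u_j=\pm\infty$ and $\psi_j=0$. Sums over $j$ run over the finite $u_j$. By the Wegner estimate the processes $\nu_n$ are tight. A \emph{limit process} is a limit in distribution of $\nu_n$ along a subsequence. It is \emph{mixed Poisson} if, given some random variable $\Lambda\ge0$, it is a Poisson process of constant density $\Lambda$.

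We measure the overlap of eigenvectors and the repulsion of eigenvalues by
\[
O_n(M)=\E\sum_{\substack{j\ne k\\ |u_j|,|u_k|\le M}}\ \sum_{x\in\G_n}|\psi_j(x)\psi_k(x)|,
\qquad
R_n=\E\sum_{j\ne k}\frac{u_k^2-1}{(1+u_j^2)(1+u_k^2)^2}.
\]

\begin{theorem}\label{thm:poisson}
Assume that $\rho>0$ almost everywhere and that $\rho''\in L^1(\R)$. Then the following are equivalent.
\begin{itemize}
\item[(a)] $O_n(M)\to0$ for every $M$.
\item[(b)] Every limit process is mixed Poisson.
\item[(c)] $R_n\to0$.
\end{itemize}
\end{theorem}

Thus a single two-point statistic decides whether the whole process is Poisson. The theorem also shows that Poisson statistics force the eigenvectors to concentrate on $o(n)$ vertices.

\begin{corollary}\label{cor}
Let $\rho$ be as in Theorem~\ref{thm:poisson} and assume that every limit process is mixed Poisson. Then, for all $M$ and $R$,
\[
\E\sum_{|u_j|\le M}\sum_x\psi_j(x)^2\,\one\{n\psi_j(x)^2\le R\}\to0 .
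\]
\end{corollary}

We call the eigenvectors near $E$ \emph{delocalized} in the opposite situation, that is, if for every $M$
\begin{equation}\tag{Del}\label{del}
\lim_{R\to\infty}\limsup_{n\to\infty}\ \E\sum_{|u_j|\le M}\sum_x\psi_j(x)^2\,\one\{n\psi_j(x)^2> R\}=0 .
\end{equation}
To define ergodicity let $f$ run over the functions $\G_n\to[-1,1]$, acting by multiplication, and for $N\le M$ put
\[
\mathcal E_n(N,M)=\sup_f\ \inf_{c\in\R}\ \frac1N\sum_{|u_k|\le N}\ \sum_{|u_l|\le M}\big|\langle\psi_k,f\psi_l\rangle-c\,\delta_{kl}\big|^2 .
\]
Our condition is
\begin{equation}\tag{Erg}\label{erg}
\lim_{N\to\infty}\ \sup_{M\ge N}\ \limsup_{n\to\infty}\ \E\,\mathcal E_n(N,M)=0 .
\end{equation}
Averaging $e^{itH_n}fe^{-itH_n}$ over times of order $n/M$ essentially retains the matrix elements with $|u_k-u_l|\le M$. So \eqref{erg} asks that, in most states near $E$, every observable has equilibrated within any fixed fraction of the Heisenberg time $n$.

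Let $\mathcal N_n$ be the empirical distribution, over $x\in\G_n$, of the sequences $(\sqrt n\,\psi_j(x))_{j\in\Z}$. The pairs $((u_j)_j,\mathcal N_n)$ are tight. By $\mathrm{Sine}_1$ we denote the bulk limit of the GOE with unit density.

\begin{theorem}\label{thm:goe}
Assume \eqref{del} and pass to a subsequence along which $((u_j)_j,\mathcal N_n)$ converges in distribution to $((u_j)_j,\mathcal N)$. Then the limit process has an asymptotic density $\Lambda$, and it is empty if $\Lambda=0$. If \eqref{erg} holds, then almost surely on $\{\Lambda>0\}$:
\begin{itemize}
\item[(a)] $\mathcal N$ is the law of $(s\,\xi_j)_{j\in\Z}$, where the $\xi_j$ are independent standard Gaussians and $s\ge0$ is independent of them;
\item[(b)] given $\Lambda$, the points $\Lambda u_j$ form the $\mathrm{Sine}_1$ process.
\end{itemize}
Conversely, {\rm(a)} implies \eqref{erg} along the subsequence.
\end{theorem}

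The variable $s^2$ is the normalized local density of states at the sampled vertex. Its law may be random.

We add two remarks on the scope of these results. The first concerns the hypotheses. Theorem~\ref{thm:poisson} covers, for example, Gaussian and Cauchy potentials. It does not cover the bounded potentials of \cite{Gei}. Theorem~\ref{thm:goe} allows compactly supported Lipschitz densities, but not the uniform density. A random $\Lambda$ cannot be excluded in this generality, because $A_n$ may contain a random multiple of the identity.

The second remark is that both theorems are criteria. They reduce eigenvalue statistics to properties of eigenvectors, and we do not verify these properties for particular graphs. Some condition like \eqref{erg} is needed for GOE statistics, as a disjoint union of two graphs shows. We prove that \eqref{erg} is necessary for Gaussian eigenvectors, but not that it is necessary for GOE statistics.

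\section{Strategy of proof}\label{sec:strategy}

We write $g_j(x)=\sqrt n\,\psi_j(x)$, $\Av_x=\frac1n\sum_x$, $\nu_n(f)=\sum_jf(u_j)$ and $p(u)=(1+u^2)^{-1}$. For $w$ in the upper half-plane $\C_+$ let
\[
G_{xy}(w)=\big\langle\delta_x,(H_n-E-w/n)^{-1}\delta_y\big\rangle=\sum_j\frac{g_j(x)g_j(y)}{u_j-w}.
\]

Theorem~\ref{thm:poisson} rests on the deficit in the Schwarz--Pick inequality for $G_{xx}$:
\[
I_x=\im G_{xx}(i),\qquad d_x=I_x-\frac{|G_{xx}'(i)|^2}{I_x},\qquad D_n=\E\,\Av_xd_x .
\]
With $a_j=g_j(x)^2p(u_j)$ and $\theta(u)=(u+i)/(u-i)$ we have $I_x=\sum_ja_j$ and $G_{xx}'(i)=\sum_ja_j\theta(u_j)$. Therefore
\begin{equation}\label{deficit}
d_x=\frac1{2I_x}\sum_{j,k}a_ja_k\,|\theta(u_j)-\theta(u_k)|^2\in[0,I_x].
\end{equation}
So $D_n$ measures overlap. The next statement is an exact form of Dyson's principle.

\begin{proposition}\label{pro:rep}
If $\rho$ is as in Theorem~\ref{thm:poisson}, then $D_n-4R_n\to0$.
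\end{proposition}

\begin{proposition}\label{pro:poi}
If $\rho$ is as in Theorem~\ref{thm:poisson} and $D_n\to0$, then every limit process is mixed Poisson.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
By Lemma~\ref{lem:overlap} below, (a) is equivalent to $D_n\to0$. By Proposition~\ref{pro:rep} so is (c), and by Proposition~\ref{pro:poi} either of them implies (b). If $\nu_n$ converges along a subsequence to a mixed Poisson process, then the moment bounds of Section~\ref{sec:general} show that $R_n$ converges to
\[
\E[\Lambda^2]\int p(u)\,du\int\frac{u^2-1}{(1+u^2)^2}\,du=0 .
\]
Hence (b) implies (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $m_n(t)$ be the expectation of $\sum_{u_j\in[t,t+1)}\Av_x\,g_j^2\one\{g_j^2\le R\}$. By Lemma~\ref{lem:shift} and \eqref{minami} below, $m_n(t)-m_n(0)\to0$ for each $t$. Fix $x$ and an integer $M$, and let $k$ maximize $|g_k(x)|$ among the $u_k\in[-M,M)$. The other indices in this window satisfy $g_j^2\le|g_jg_k|$, and the index $k$ contributes at most $R$. Thus $2Mm_n(0)\le R+O_n(M)+o(1)$. By Theorem~\ref{thm:poisson}, $\limsup_n m_n(0)\le R/2M$, and $M$ is arbitrary.
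\end{proof}

For Theorem~\ref{thm:goe} we pass to a limiting object. Give each vertex the mark $(V_x,G_{xx}(i),(g_j(x))_j)$ and let $\M_n$ be the empirical distribution of the marks. By \eqref{wegner} below and $\Av_xg_j^2\le1$, a further subsequence of $((u_j)_j,\M_n)$ converges in distribution to a pair $(u,\M)$. The finite $u_j$ form the limit process $\nu$.

Given $(u,\M)$, draw countably many independent marks $(V_a,G_{aa}(i),(g_j(a))_j)$ from $\M$. We call their indices \emph{sites}. We write $\Av_a$, or simply $\Av$, for integration over the mark of $a$. Define
\begin{align*}
G_{aa}(w)&=G_{aa}(i)+\sum_jg_j(a)^2\Big(\frac1{u_j-w}-\frac1{u_j-i}\Big),\\
G_{ab}(w)&=\sum_j\frac{g_j(a)g_j(b)}{u_j-w}\qquad(a\ne b),
\end{align*}
where the second series converges in $L^2(\M\otimes\M)$. For a bounded function $f$ of the mark let
\[
\hat f_l=\Av[fg_l],\qquad [f]_{kl}=\Av[fg_kg_l],
\]
and let
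\[
\mathcal E(N)=\sup_{-1\le f\le1}\ \inf_c\ \frac1N\sum_{|u_k|\le N}\big\|([f]-c)e_k\big\|^2 ,
\]
where $(e_k)$ is the standard basis of $\ell^2$.

\begin{proposition}\label{pro:array}
Assume \eqref{del}.
\begin{itemize}
\item[(i)] The $g_j$ are orthonormal in $L^2(\M)$. Jointly with $\nu$, the law of the array $(V_a,G_{ab})$ is invariant under real shifts of the spectral parameter.
\item[(ii)] As $\eta\to\infty$, $G_{aa}(i\eta)$ converges almost surely to a finite limit $\gamma_a$, and $G_{ab}(i\eta)\to0$ in probability for $a\neq b$. The variable $\beta_a=\im\gamma_a$ is the limit in $L^1$ of $\im G_{aa}(i\eta)$ and of $\frac\pi{2N}\sum_{|u_j|\le N}g_j(a)^2$. The process $\nu$ has the asymptotic density $\Lambda=\Av\beta/\pi$. Almost surely $g(a)=0$ if $\beta_a=0$, and $\nu=0$ if $\Lambda=0$.
\item[(iii)] Let $Q$ be a finite set of sites and $T=\diag(V_a+i)_{a\in Q}$. The \emph{cavity array}, consisting of $(V_a)_{a\notin Q}$ and of
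\[
G^Q_{ab}=G_{ab}+G_{aQ}(T^{-1}-G_{QQ})^{-1}G_{Qb},
\]
is independent of $(V_a)_{a\in Q}$, which are independent with density $\rho$. It determines $\Lambda$, the $\gamma_a$ with $a\notin Q$, and the events $\{\beta_a>0\}$.
\item[(iv)] Condition \eqref{erg} holds along the subsequence if and only if $\E\,\mathcal E(N)\to0$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{pro:gauss}
Assume \eqref{del} and \eqref{erg}. Almost surely on $\{\Lambda>0\}$, under $\M$ and given $(V,\gamma)$, the $g_j$ are independent centered Gaussians of variance $\beta/(\pi\Lambda)$.
\end{proposition}

\begin{proposition}\label{pro:sine}
Assume \eqref{del} and the conclusion of Proposition~\ref{pro:gauss}. Then, given $\Lambda>0$, the points $\Lambda u_j$ form the $\mathrm{Sine}_1$ process.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:goe}]
The three propositions give everything but the converse. So let $g_j=s\xi_j$ as in (a), and note that $\Av s^2=1$. Split a function $|f|\le1$ into $f_1=f\one\{s^2\le R\}$ and $f_2=f-f_1$. The functions $\xi_k\xi_l-\delta_{kl}$, $k\le l$, are orthogonal. With $c=\Av[f_1s^2]$, Bessel's inequality gives $\sum_{k,l}|[f_1]_{kl}-c\delta_{kl}|^2\le2R^2$. Moreover $\|[f_2]\|\le\epsilon_R=\Av[s^2\one\{s^2>R\}]$. Hence
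\[
\mathcal E(N)\le\frac{4R^2}N+2\epsilon_R^2\,\frac{\nu([-N,N])}N .
\]
Take expectations, let $N\to\infty$ and then $R\to\infty$, and apply Proposition~\ref{pro:array}(iv).
\end{proof}

\section{Some general estimates}\label{sec:general}

The following known bounds hold for every $A_n$ and every interval $J$. Averaging over $V_x$ gives (see \cite{AWbook})
\begin{equation}\label{wegner}
\E\sum_{u_j\in J}g_j(x)^2\le\|\rho\|_\infty|J|,\qquad \mathbb P\big[|G_{xx}(w)|>t\big]\le\frac{2\|\rho\|_\infty}t .
\end{equation}
The generalized Minami estimate \cite{Min,CGK} states that $N=\nu_n(J)$ satisfies
\begin{equation}\label{minami}
\E\big[N(N-1)\cdots(N-k+1)\big]\le(C_0|J|)^k ,
\end{equation}
where $C_0$ depends only on $\|\rho\|_\infty$. Consequently $\nu_n(J)$ has all exponential moments, $\nu_n(p)$ has all moments, and $\nu_n(p\one_{|u|>M})$ has $L^r$ norm at most $C_r/M$, uniformly in $n$. We may therefore pass to a limit process in expectations of products of factors $e^{\nu_n(f)}$ with $f\in C_c(\R)$ and $\nu_n(\phi)$ with continuous $\phi=O(p)$.

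\begin{lemma}\label{lem:shift}
For every $t$ the total variation distance between the laws of $(V_x)_x$ and $(V_x+t/n)_x$ tends to zero.
\end{lemma}

\begin{proof}
We have $\rho'=0$ almost everywhere on $\{\rho=0\}$. So the derivative of the product density in the direction $(1/n,\dots,1/n)$ has $L^1$ norm $\E|\Av_x(\rho'/\rho)(V_x)|$. This tends to zero by the law of large numbers.
\end{proof}

\begin{lemma}\label{lem:overlap}
We have $D_n\to0$ if and only if $O_n(M)\to0$ for every $M$.
\end{lemma}

\begin{proof}
Let $J=[-M,M]$. Since $|\theta|=1$ and $2\sqrt{a_ja_k}\le I_x$ for $j\ne k$, \eqref{deficit} gives
\[
d_x\le\sum_{j\ne k;\ u_j,u_k\in J}|g_j(x)g_k(x)|+4\sum_{u_k\notin J}a_k .
\]
Hence $D_n\le O_n(M)+C/M$.

Conversely, let $u_j,u_k\in J$ with $|u_j-u_k|\ge\delta$. Then \eqref{deficit} gives $g_j^2g_k^2\le C_{M,\delta}I_xd_x$, so that $\Av_x|g_jg_k|\le C_{M,\delta}(\nu_n(p)\,\Av_xd_x)^{1/2}$. The expected number of pairs in $J$ at distance less than $\delta$ is at most $C_M\delta$ by \eqref{minami}, and each contributes at most one to $O_n(M)$. Thus $O_n(M)\le C_{M,\delta}D_n^{1/2}+C_M\delta$.
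\end{proof}

\section{Cauchy jumps of the potential}\label{sec:cauchy}

In this section $\rho$ is as in Theorem~\ref{thm:poisson}. The generator of the Cauchy process is
\[
\LL f(v)=\frac1{2\pi}\int_\R\frac{f(v+s)+f(v-s)-2f(v)}{s^2}\,ds .
\]
It multiplies $e^{itv}$ by $-|t|$, and $\LL p(u)=(u^2-1)/(1+u^2)^2$. Let $\LL_x$ denote $\LL$ acting on the variable $V_x$, and let $\mathcal A=\Av_x\LL_x$.

\begin{lemma}\label{lem:inv}
Let $F_n$ be $\nu_n(p)^2$, $\nu_n(p^2)$, or $e^{\nu_n(f)}$ with $f\in C_c^\infty(\R)$. Then $\E\,\mathcal AF_n\to0$.
\end{lemma}

\begin{proof}
For fixed $n$, $F_n$ is bounded and has two bounded derivatives in each $V_x$. Since $\rho''\in L^1$, we have $\LL\rho\in L^1$ and $\int\LL\rho=0$. Since $\rho>0$, the function $\ell=\LL\rho/\rho$ lies in $L^1(\rho)$ and has mean zero. By symmetry of $\LL$,
\[
\E\,\mathcal AF_n=\E\big[F_n\,\Av_x\ell(V_x)\big].
\]
By interlacing, a change of $V_x$ changes $\nu_n(f)$ by at most $\|f'\|_1$. So $\E[F_n|V_x]$ is bounded uniformly in $n$ and $x$, and so is $\E F_n^2$. Write $\ell=\ell_1+\ell_2$, where $\ell_1$ is bounded with mean zero and $\|\ell_2\|_{L^1(\rho)}\le\epsilon$. Then $|\E\,\mathcal AF_n|\le C\|\ell_1\|_\infty n^{-1/2}+C\epsilon$.
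\end{proof}

We now compute $\mathcal A$. For $t>0$ the function $\tr e^{itn(H_n-E)}$ is bounded and analytic in $V_x\in\C_+$, so $\LL_x$ acts on it as $i\,\partial/\partial V_x$. This gives $\LL_x\sum_je^{itu_j}=-|t|\sum_jg_j(x)^2e^{itu_j}$, and the case $t<0$ follows by conjugation. By Fourier inversion,
\begin{equation}\label{linear}
\LL_x\nu_n(f)=\sum_jg_j(x)^2\,\LL f(u_j),\qquad \mathcal A\,\nu_n(f)=\nu_n(\LL f),
\end{equation}
for $f=p$, $f=p^2$ and $f\in C_c^\infty$.

Adding $s=-1/r$ to $V_x$ changes $\nu_n(f)$ by $\Delta_r(G_{xx})$, where for a Herglotz function $h$
\begin{equation}\label{krein}
\Delta_r(h)=\frac1\pi\int f'(u)\,\arg\big(h(u+i0)-r\big)\,du .
\end{equation}
This is Krein's trace formula for a rank-one perturbation. For $f=p$ the resolvent identity gives $\Delta_r(h)=\im\big(h'(i)/(r-h(i))\big)$. The jump measure $ds/(\pi s^2)$ becomes $dr/\pi$.

\begin{proof}[Proof of Proposition~\ref{pro:rep}]
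For $f=p$ and $h=G_{xx}$ we have $\int(r-h(i))^{-2}dr=0$, and therefore
\[
\frac1\pi\int\Delta_r(h)^2\,dr=\frac{|h'(i)|^2}{2\im h(i)}=\frac{I_x-d_x}2 .
\]
With \eqref{linear} and $\Av_xI_x=\nu_n(p)$ this yields
\[
\mathcal A\,\nu_n(p)^2=2\nu_n(p)\,\nu_n(\LL p)+\tfrac12\nu_n(p)-\tfrac12\Av_xd_x .
\]
For a single level, $n=1$, the same formula reads $\LL(p^2)=2p\,\LL p+\frac12p$. Subtracting $\mathcal A\,\nu_n(p^2)=\nu_n(\LL(p^2))$ we obtain
\[
\mathcal A\big[\nu_n(p)^2-\nu_n(p^2)\big]=2\sum_{j\ne k}p(u_j)\,\LL p(u_k)-\tfrac12\Av_xd_x .
\]
Take expectations and apply Lemma~\ref{lem:inv}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:poi}]
We show that, if $D_n\to0$, then $\mathcal A$ asymptotically moves the eigenvalues independently. Fix $f\in C_c^\infty$ and put
\[
\Psi(h)=\frac1\pi\int\big(e^{\Delta_r(h)}-1-\Delta_r(h)\big)\,dr .
\]
Then
\begin{equation}\label{expo}
\LL_xe^{\nu_n(f)}=e^{\nu_n(f)}\Big(\sum_jg_j(x)^2\,\LL f(u_j)+\Psi(G_{xx})\Big).
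\end{equation}
For $c>0$ and real $c'$ we have $\Psi(ch+c')=c\Psi(h)$. For $h_u(w)=1/(u-w)$ the case $n=1$ gives $\LL f(u)+\Psi(h_u)=e^{-f(u)}\LL e^f(u)$.

The Herglotz functions with $h(i)=i$ are the functions $h(w)=\int\frac{1+uw}{u-w}\,\mu(du)$, where $\mu$ is a probability measure on $\R\cup\{\infty\}$. They form a compact set, and we write $\Psi[\mu]=\Psi(h)$. We claim that $\Psi[\mu]$ is continuous. For each $r$ the harmonic function $\arg(h-r)$ depends continuously on $\mu$. Hence so do its boundary values, in the weak-$*$ topology, and so does $\Delta_r(h)$. The Poisson formula at $w=i$ and $\int f'=0$ give
\[
|\Delta_r(h)|\le\|f'/p\|_\infty\min\big\{\arg(i-r),\,\pi-\arg(i-r)\big\}\le\frac C{1+|r|}.
\]
The claim follows by dominated convergence.

The continuous function $\Psi[\mu]-\int\Psi[\delta_u]\,\mu(du)$ vanishes at point masses. These are the only zeros of $1-|\int\theta\,d\mu|^2$. By compactness, for each $\epsilon>0$,
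\[
\Big|\Psi[\mu]-\int\Psi[\delta_u]\,\mu(du)\Big|\le\epsilon+C_\epsilon\Big(1-\Big|\int\theta\,d\mu\Big|^2\Big).
\]
Apply this to $\mu=I_x^{-1}\sum_ja_j\delta_{u_j}$ and multiply by $I_x$. The result is
\[
\Big|\Psi(G_{xx})-\sum_jg_j(x)^2\,\Psi(h_{u_j})\Big|\le\epsilon I_x+C_\epsilon d_x .
\]
Now $\Av_xd_x\le\nu_n(p)$ tends to zero in $L^1$, and hence in $L^2$. So \eqref{expo} and Lemma~\ref{lem:inv} show that every limit process $\nu$ satisfies
\[
\E\big[e^{\nu(f)}\,\nu(e^{-f}\LL e^f)\big]=0 .
\]
Choose $e^f=1+t\phi$ with $\phi\in C_c^\infty$ and $t$ small. Then
\[
\E\sum_j\LL\phi(u_j)\prod_{k\ne j}\big(1+t\phi(u_k)\big)=0 .
\]
Let $\rho_k$ be the $k$-th factorial moment measure of $\nu$. Expanding in $t$, which \eqref{minami} allows, and polarizing, we find
\begin{equation}\label{harmonic}
\sum_{m=1}^k\int\phi_1\otimes\dots\otimes\LL\phi_m\otimes\dots\otimes\phi_k\ d\rho_k=0\qquad\text{for all }\phi_1,\dots,\phi_k\in C_c^\infty .
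\end{equation}
Lemma~\ref{lem:liouville} in the appendix shows that $\nu$ is mixed Poisson.
\end{proof}

\section{The limiting array}\label{sec:array}

\subsection{Proof of Proposition~\ref{pro:array}: Basic properties}

(i) We may assume that $((u_j)_j,\M_n)$ converges almost surely. Since $\int g_j^2\,d\M_n=1$, condition \eqref{del} gives $\int g_j^2\,d\M=1$ whenever the limit of $u_j$ is finite. So the joint law of finitely many such $g_j$ converges in the quadratic Wasserstein distance, and orthonormality passes to the limit. For fixed $w$ and large $M$, \eqref{wegner} gives
\[
\E\,\Av_x\sum_{|u_j|>M}\frac{g_j(x)^2}{u_j^2}+\E\,\Av_x\Av_y\Big|\sum_{|u_j|>M}\frac{g_j(x)g_j(y)}{u_j-w}\Big|^2\le\frac CM ,
\]
uniformly in $n$ and also in the limit. Thus the array $(V_a,G_{ab})$ is the limit in distribution of the corresponding array at independent uniform vertices, and $\im G_{aa}(w)=\sum_jg_j(a)^2\im(u_j-w)^{-1}$. Shift invariance follows from Lemma~\ref{lem:shift}.

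(ii) We argue as in \cite{AW15}. The number $(G_{aa}(i+i\eta)+i)^{-1}$ is a Poisson average of the bounded stationary process $t\mapsto(G_{aa}(t+i)+i)^{-1}$. By the ergodic theorem it converges almost surely, and by \eqref{wegner} the limit is not zero. This defines $\gamma_a$. For $a\neq b$ we have $\E|G_{ab}(i\eta)|^2=\E\sum_j|u_j-i\eta|^{-2}\le C/\eta$.

The statements on $\beta_a$ are the ergodic theorem for the stationary measure $\sum_jg_j(a)^2\delta_{u_j}$. Integrating over the mark of $a$ gives $\pi\Lambda=\Av\beta$. Finally, a stationary random measure vanishes almost surely on the event that its density vanishes.

(iii) The matrix $T^{-1}-G_{QQ}$ has negative definite imaginary part, so $G^Q$ is a continuous function of the array. For finite $n$ and distinct sampled vertices, $G^Q$ is the Green function of the operator in which $V_a$ is replaced by $-i$ for all $a\in Q$. It is independent of these $V_a$, and independence passes to the limit. By (ii), $G^Q_{aa}(i\eta)\to\gamma_a$ for $a\notin Q$, and these variables determine $\Lambda$ by the law of large numbers. For $a\in Q$ the limit is $\gamma_a'=\gamma_a/(1-(V_a+i)\gamma_a)$. We have $\beta_a>0$ exactly if $\gamma_a'\ne0$ and $-i-1/\gamma_a'=V_a-1/\gamma_a$ lies in $\C_+$.

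(iv) The variable $\mathcal E_n(N,M)$ depends only on the joint law of the $g_l$ with $|u_l|\le M$ and on which $u_l$ lie in $[-N,N]$. It is continuous in the quadratic Wasserstein distance, since $f$ can be transferred along a coupling by conditional expectation. It is also bounded by $\nu_n([-N,N])/N$. So its expectation converges to that of the same functional of $(u,\M)$. The optimal constant $c$ is the mean of the $[f]_{kk}$ with $|u_k|\le N$ and does not depend on $M$. Hence the limiting functional increases to $\mathcal E(N)$ as $M\to\infty$. \qed

\subsection{Proof of Proposition~\ref{pro:gauss}: Gaussian eigenvectors}

All quotients by $\Av\beta$ are set to zero on $\{\Lambda=0\}$. For distinct sites $x,y$ put
\[
\chi^\eta_{yx}=\eta\re G_{yx}(i\eta)=\sum_l\chi^\eta(u_l)\,g_l(y)g_l(x),\qquad\chi^\eta(u)=\frac{\eta u}{u^2+\eta^2}.
\]
The function $\chi^\eta$ selects the levels at distance of order $\eta$. Ergodicity enters only through the next lemma.

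\begin{lemma}\label{lem:average}
Let $f$ and $f_1$ be complex functions of the mark, bounded by a constant. They may depend on $(u,\M)$ and on sites other than $x$ and $y$. Put $f_*=\Av[\beta f]/\Av\beta$. Then, in $L^1$ as $M\to\infty$,
\[
\frac1{\ln M}\int_1^M\Av_x\Av_y\big[f_1(y)\,\chi^\eta_{yx}\,G_{yx}(i)\,f(x)\big]\,\frac{d\eta}\eta\ \longrightarrow\ f_*\,\Av[\beta f_1].
\]
\end{lemma}

\begin{proof}
By orthonormality, $[f]$ and $[f_1]$ are bounded operators on $\ell^2$. The integrand equals the absolutely convergent sum
\[
\sum_{k,l}\frac{\chi^\eta(u_l)}{u_k-i}\,[f_1]_{kl}\,[f]_{kl}.
\]
Write $[f]=f_*+B$. Since $\frac{\chi^\eta(u)}{u-i}=\frac\eta{u^2+\eta^2}\big(1+\frac i{u-i}\big)$, the scalar part contributes $f_*\Av_y[f_1(y)\im G_{yy}(i\eta)]$, up to an error of mean size $O(\eta^{-1}\ln(2\eta))$. This converges to the claimed limit.

By Proposition~\ref{pro:array}(ii), the mean of the $[f]_{kk}$ with $|u_k|\le N$ converges to $f_*$ in probability on $\{\Lambda>0\}$. Together with $\E\,\mathcal E(N)\to0$ and the Schwarz inequality this gives
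\begin{equation}\label{rk}
\E\,\frac1N\sum_{|u_k|\le N}\|Be_k\|\to0 .
\end{equation}
The logarithmic average of $\chi^\eta(u_l)$ has modulus at most $m_l/\ln M$, where $m_l=\min\{\pi/2,M/|u_l|\}$. So the terms of $B$ with $|u_k|\le M$ contribute at most
\[
\frac C{\ln M}\sum_{|u_k|\le M}\frac{\|Be_k\|}{|u_k-i|}.
\]
The expectation of this tends to zero by \eqref{rk} and a dyadic decomposition. By the Schwarz inequality, the terms with $|u_k|>M$ contribute at most
\[
\frac C{\ln M}\Big(\sum_{|u_k|>M}u_k^{-2}\Big)^{1/2}\Big(\sum_lm_l^2\Big)^{1/2}.
\]
The two sums have expectations $O(1/M)$ and $O(M)$, so this term has expectation $O(1/\ln M)$.
\end{proof}

We now derive Stein's identity \cite{Ste} for linear combinations of the $g_j$. Fix sites $1,\dots,m$, real numbers $t_1,\dots,t_m$, and a finite set $W\subset\C_+$ containing $i$. Let $F$ be a real, smooth, compactly supported function of the variables $V_a$ and $G_{ab}(w)$ with $a,b\le m$ and $w\in W$. For any further site $y$ put
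\[
Y(y)=\sum_{a\le m}t_aG_{ya}(i),\qquad Z(y)=\im Y(y)=\sum_jq_jg_j(y),\qquad q_j=p(u_j)\sum_{a\le m}t_ag_j(a).
\]
The $\ell^2$ norm $|q|$ is bounded on the support of $F$. For a real $\phi\in C_c^\infty(\R\times\R\times\C)$ let $\Phi(y)=\phi(Z(y),V_y,\gamma_y)$, and let $\Phi'(y)$ be the corresponding derivative in the first argument.

We integrate by parts in the potential at one more site $x$. If $\beta_x>0$, the functions
\[
\Sigma=V_x-1/G_{xx},\qquad\tau_a=G_{ax}/G_{xx},\qquad G_{ab}-\tau_a\tau_bG_{xx}
\]
are determined by the cavity array for $Q=\{x\}$. Let $\Omega_R$ be the event that
\begin{itemize}
\item $\beta_x>0$,
\item $|\Sigma|\le R$ and $\im\Sigma\ge1/R$ on $W\cup i[1,\infty)$, and
\item $|\tau_a|\le R$ on $W$ for all $a\le m$.
\end{itemize}
This event is determined by the cavity array, and it increases to $\{\beta_x>0\}$ as $R\to\infty$. Let $\partial$ denote the derivative in $V_x$ with the cavity array fixed. On $\Omega_R$ we have, for all sites $a,b$ including $x$ and $y$,
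\[
\partial G_{ab}=-G_{ax}G_{xb},\qquad\text{and also}\qquad\gamma_x=\frac1{V_x-\Sigma(i\infty)},\quad\partial\gamma_y=0 .
\]
Choose $\zeta\in C_c^\infty(\{\rho>0\})$ with $0\le\zeta\le\rho$ and put
\[
\kappa(x)=\one_{\Omega_R}\frac{\zeta(V_x)}{\rho(V_x)},\qquad
\omega(x)=\frac{\kappa(x)Z(x)}{\beta_x},\qquad
h(x)=\frac{\one_{\Omega_R}}{\rho(V_x)}\,\partial\Big(\frac{\zeta(V_x)Z(x)F}{\beta_x}\Big).
\]
The functions $\omega$, $h$, $\omega Y$ and $\omega G_{xx}(i\eta)$, $\eta\ge1$, are bounded by a constant and do not depend on the site $y$. By Proposition~\ref{pro:array}(iii),
\[
\E\Big[\frac{\one_{\Omega_R}}{\rho(V_x)}\,\partial\Big(\frac{\zeta(V_x)Z(x)F}{\beta_x}\,\chi^\eta_{yx}\,\Phi(y)\Big)\Big]=0 .
\]
All terms here are integrable because $G_{yx}(w)$ is square integrable. The product rule gives $\E[T_1+FT_2+FT_3]=0$, where
\begin{align*}
T_1&=\Av_x\Av_y\big[h(x)\,\chi^\eta_{yx}\,\Phi(y)\big]=\sum_l\chi^\eta(u_l)\,\hat h_l\,\hat\Phi_l ,\\
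T_2&=-\re\sum_l\frac\eta{u_l-i\eta}\,\hat\Phi_l\ \Av_x\big[\omega(x)G_{xx}(i\eta)g_l(x)\big],\\
T_3&=-\im\Av_x\Av_y\big[\Phi'(y)\,\chi^\eta_{yx}\,G_{yx}(i)\,\omega(x)Y(x)\big].
\end{align*}

Let $\eta\to\infty$. By Bessel's inequality $T_1$ and $T_2$ are bounded by a constant. Since $\chi^\eta\to0$ pointwise, $T_1\to0$. Since $\eta/(u_l-i\eta)\to i$ and $\omega G_{xx}(i\eta)\to\omega\gamma_x$ in $L^2(\M)$,
\[
T_2\to\sum_l\hat\Phi_l\,\Av[\omega\beta g_l]=\sum_l\hat\Phi_l\,\Av[\kappa Zg_l].
\]
To $T_3$ we apply Lemma~\ref{lem:average} with $f=\omega Y$, for which $\im f_*=\Av[\kappa Z^2]/\Av\beta$. Averaging the identity over $\ln\eta$ therefore yields
\[
\E\Big[F\Big(\sum_l\hat\Phi_l\,\Av[\kappa Zg_l]-\frac{\Av[\kappa Z^2]}{\Av\beta}\,\Av[\beta\Phi']\Big)\Big]=0 .
\]
Now let $R\to\infty$ and $\zeta\to\rho$, so that $\kappa\to\one\{\beta>0\}$. Since $Z=0$ where $\beta=0$, dominated convergence gives $\E[FX]=0$ for
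\[
X=\Av[Z\Phi]-\frac{|q|^2}{\pi\Lambda}\,\Av[\beta\Phi'].
\]
By the law of large numbers, $X$ is a function of the array $(V_a,G_{ab})$ of the sites $1,2,\dots$. We may enlarge $m$ and $W$, adding coefficients $t_a=0$, and $F$ is arbitrary. Hence $X=0$ almost surely.

Using countably many $\phi$, we conclude that under $\M$ and given $(V,\gamma)$ the variable $Z=\sum_jq_jg_j$ satisfies Stein's identity. So it is a centered Gaussian of variance $|q|^2\beta/(\pi\Lambda)$. Almost surely this holds for all $m$ and all rational $t_a$. Given $(u,\M)$, the vectors $(p(u_j)g_j(a))_j$ are independent and identically distributed in $\ell^2$, with the injective second moment matrix $\diag(p(u_j)^2)$. Their span is therefore dense, and the conclusion extends to all $q\in\ell^2$. \qed

\subsection{Proof of Proposition~\ref{pro:sine}: Identification of the limit}

We show that the normalized Green matrix of $m$ sites is the Cayley transform of a matrix from the circular orthogonal ensemble $\mathrm{COE}(m)$. This is the law known for chaotic cavities \cite{Bro}. We then read $\nu$ off its largest eigenvalues, as in \cite{BO}. Recall that $\mathrm{COE}(m)$ is the unique law on symmetric unitary $m\times m$ matrices that is invariant under $S\mapsto USU^T$ for all $U\in U(m)$. If $\vartheta_k\in(-\pi,\pi]$ are its eigenphases, then the points $m\vartheta_k/2\pi$ converge to $\mathrm{Sine}_1$ \cite{For}.

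Work on $\{\Lambda>0\}$ and discard the sites with $\beta_a=0$. This selection is shift invariant and is determined by the cavity arrays, so shift invariance and independence in Proposition~\ref{pro:array} remain valid. Let $Q$ consist of the first $m\ge2$ remaining sites. Write $G=G_{QQ}$, $\Gamma=\diag(\gamma_a)$, $B=\im\Gamma$, and
\[
\tilde G(w)=B^{-1/2}\big(G(w)-\re\Gamma\big)B^{-1/2},\qquad S(w)=\big(\tilde G(w)-i\big)\big(\tilde G(w)+i\big)^{-1}.
\]
Then $\tilde G(i\eta)\to i$ in probability. By assumption $g_j(a)=(\beta_a/\pi\Lambda)^{1/2}\xi_j(a)$, where the $\xi_j\in\R^m$ are independent standard Gaussian vectors, independent of $u$ and of $(V_a,\gamma_a)_{a\in Q}$. Almost surely no $u_j$ is zero, and
\[
\tilde G(0)-\tilde G(i\eta)=\frac1{\pi\Lambda}\sum_j\xi_j\xi_j^T\Big(\frac1{u_j}-\frac1{u_j-i\eta}\Big).
\]
Given $u$, the centered part of this sum converges in $L^2$ as $\eta\to\infty$. Hence its mean converges too, and with a scalar $c(u)$
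\begin{equation}\label{series}
\tilde G(0)=c(u)+\frac1{\pi\Lambda}\sum_j\frac{\xi_j\xi_j^T-1}{u_j}.
\end{equation}
So, given $\Lambda$ and $(V_a,\gamma_a)_{a\in Q}$, the law of $S(0)$ is invariant under conjugation by $O(m)$.

\emph{Step 1: invariance under $SU(m)$.} On $\C_+$ we have $\im G>0$, so we can define
\[
\Sigma=\diag(V_a)-G^{-1}=-i-(G^Q_{QQ})^{-1},\qquad\sigma=\diag(V_a-1/\gamma_a).
\]
Both are determined by the cavity array. From $G-\Gamma=\Gamma(\Sigma-\sigma)G$, $G-\bar\Gamma=\bar\Gamma(\Sigma-\bar\sigma)G$ and $B=|\Gamma|^2\im\sigma$ we get
\[
S=DS^\circ D,\qquad D=\Gamma/|\Gamma|,\qquad S^\circ=(\im\sigma)^{-1/2}(\Sigma-\sigma)(\Sigma-\bar\sigma)^{-1}(\im\sigma)^{1/2}.
\]
This factorization extends to $w=0$ by continuity.

Let $\mu$ be the law of $S^\circ(0)$ given $(\Lambda,\sigma)$. By Proposition~\ref{pro:array}(iii) it does not change if we also condition on $(V_a)_{a\in Q}$. So for almost all values of these $V_a$, the closed subgroup of $U(m)$ that preserves $\mu$ contains $D^{-1}O(m)D$. The entry $D_{aa}$ is the phase of $1/(V_a-\sigma_{aa})$, which is strictly monotone in $V_a$, and $\{\rho>0\}$ contains an interval. Therefore the Lie algebra of this subgroup contains $e^{i\alpha}e_ae_b^T-e^{-i\alpha}e_be_a^T$ for all $a\ne b$ and all $\alpha$ in an interval. These matrices generate $\mathfrak{su}(m)$. Hence $\mu$ is invariant under $SU(m)$, and so is the law of $S(0)$ given $\Lambda$.

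\emph{Step 2: the determinant.} For $k\ge1$ the function $(\det S(w))^k$ is bounded and analytic in $\C_+$. By the Poisson formula and shift invariance,
\[
\E\big[(\det S(0))^k\,\big|\,\Lambda\big]=\E\big[(\det S(i\eta))^k\,\big|\,\Lambda\big].
\]
The right side tends to zero as $\eta\to\infty$. So $\det S(0)$ is uniform on the circle. Every symmetric unitary matrix has the form $UU^T$, so $SU(m)$ acts transitively on those with a given determinant. Together with Step~1 this shows that $S(0)$ has the law $\mathrm{COE}(m)$ given $\Lambda$.

\emph{Step 3: the largest eigenvalues.} The eigenvalues of $\tilde G(0)/m$ are $-m^{-1}\cot(\vartheta_k/2)$. Given $\Lambda$, as $m\to\infty$ they converge in distribution, vaguely on $\R\setminus\{0\}$, to the points $-1/(\pi s_k)$, where $(s_k)$ is $\mathrm{Sine}_1$.

On the other hand, split the sum in \eqref{series} at $|u_j|=M$. Given $u$, the terms with $|u_j|>M$ contribute to $\tilde G(0)/m$ a matrix whose squared Hilbert--Schmidt norm has mean at most $2(\pi\Lambda)^{-2}\sum_{|u_j|>M}u_j^{-2}$. This is small for large $M$, uniformly in $m$. The remaining scalar terms are $O(1/m)$. The finitely many vectors $\xi_j/\sqrt m$ with $|u_j|\le M$ become orthonormal by the law of large numbers. By Weyl's inequalities the spectrum of $\tilde G(0)/m$ thus converges in probability, vaguely on $\R\setminus\{0\}$, to the points $1/(\pi\Lambda u_j)$.

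So, given $\Lambda$, the points $\Lambda u_j$ have the law of the points $-s_k$. Since $\mathrm{Sine}_1$ is invariant under reflection, the proof is complete. \qed

\appendix

\section{Processes invariant under independent Cauchy motions}

The following lemma is a version, in terms of moments, of a classical fact about independent particle systems; see \cite{Lig}.

\begin{lemma}\label{lem:liouville}
A point process on $\R$ that satisfies \eqref{minami} and \eqref{harmonic} for all $k$ is mixed Poisson.
\end{lemma}

\begin{proof}
Let $\|\phi\|_*=\sum_{l\in\Z}\sup_{[l,l+1]}|\phi|$. By \eqref{minami} and H\"older's inequality, $\rho_k$ gives mass at most $C_k$ to every unit cube. Hence
\[
\Big|\int\phi_1\otimes\dots\otimes\phi_k\,d\rho_k\Big|\le C_k\prod_m\|\phi_m\|_* .
\]
Translations change $\|\cdot\|_*$ by at most a factor two, and so $\|\LL\phi\|_*\le C(\|\phi\|_*+\|\phi''\|_*)$. Let $P_t=e^{t\LL}$ be convolution with the Cauchy density of width $t$. By approximation, \eqref{harmonic} extends to the functions $P_t\phi_m$. Therefore $\int P_t\phi_1\otimes\dots\otimes P_t\phi_k\,d\rho_k$ does not depend on $t$.

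If $\int\phi_1=0$, then $\phi_1$ is the derivative of a function in $C_c^\infty$, and $\|P_t\phi_1\|_*=O(1/t)$. The other factors remain bounded, so the integral vanishes. By symmetry, $\rho_k$ is a constant $c_k$ times Lebesgue measure, and $c_k\le C_0^k$ by \eqref{minami}.

The moments of $\nu([0,N])/N$ converge to the $c_k$. So the $c_k$ are the moments of a random variable $\Lambda\in[0,C_0]$. The mixed Poisson process with density $\Lambda$ has the same factorial moment measures as $\nu$. By \eqref{minami} these measures determine the law.
\end{proof}

\end{document}
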